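\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\sa}{\mathscr A}
\newcommand{\so}{\mathscr O}
\newcommand{\eps}{\varepsilon}
\newcommand{\eet}{\text{\rm\'et}}
\newcommand{\OS}{\mathrm{OS}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dlog}{dlog}
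\DeclareMathOperator{\im}{im}

\begin{document}
\title[Integral $p$-adic \'etale cohomology of complements of hyperplanes]
{Integral $p$-adic \'etale cohomology of complements of hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the integral $p$-adic \'etale cohomology ring of the complement of any compact set of
hyperplanes in a non-archimedean projective space. The case of Drinfeld symmetric spaces over
$p$-adic fields is a theorem of Colmez--Dospinescu--Nizio\l. We deduce our computation from a
statement about complements of tubes, valid for every set of hyperplanes: when the radius of the
tubes is divided by $|p|^{m+1/(p-1)}$, the restriction map on cohomology modulo $p^m$ factors
through an explicit Orlik--Solomon algebra. This constant is optimal. We also prove a K\"unneth
formula, and the analogue of the computation in characteristic $p$. No $p$-adic Hodge theory is used.
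\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
{\Small\tableofcontents}

\section{Introduction}

Let $C$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value,
let $p$ be its residue characteristic, and let $d\geq1$. If $\sa$ is a nonempty set of hyperplanes
of $\PP^d_C$, compact as a set of $C$-points of the dual projective space, then
$$X:=\PP^d_C\setminus\bigcup_{H\in\sa}H$$
is a rigid analytic variety. Taking for $\sa$ all the hyperplanes defined over a local field
$K\subset C$ gives the Drinfeld symmetric space $\mathbb H^d_C$. For $K$ finite over $\Q_p$, Colmez,
Dospinescu and Nizio\l\ \cite{CDN2} identified $H^i_{\eet}(\mathbb H^d_C,\Z_p(i))$ with the dual of a
generalized Steinberg representation. This refined their rational computation \cite{CDN1} and
matched the result of Schneider and Stuhler \cite{SS} for coefficients prime to $p$. Their proof goes
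through the $A_{\rm inf}$-cohomology of the standard semistable model. It depends on the acyclicity
of the sheaves of differentials of that model and on the representation theory of ${\rm GL}_{d+1}(K)$.

We show here that their theorem holds for every compact $\sa$ and in every characteristic, and that
it is the limit of a sharp statement about affinoids. For $i\geq0$, let $\Sp_i(\sa)$ be the group of
locally constant functions $f:\sa^{i+1}\to\Z$ that vanish on linearly dependent tuples and satisfy
\begin{equation}\label{cocycle}
\sum_{k=0}^{i+1}(-1)^kf(H_0,\dots,\widehat{H_k},\dots,H_{i+1})=0 .
\end{equation}
For the Drinfeld space this is the generalized Steinberg representation $\Sp_i(\Z)$, by \cite{SS}.
We write $\ell_H$ for an equation of $H$ of norm $1$, and $\{u\}$ for the Kummer class of an
invertible function $u$. Our first result is the following.

\begin{theorem}\label{main1}
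Let $\sa$ be any nonempty compact set of hyperplanes and let $i\geq0$.
\begin{enumerate}
\item Let $\Lambda$ be $\Z/n$, $n\geq 1$, or $\Z_l$, where $l$ is any prime, possibly $p$. There is a
unique topological isomorphism of $\Lambda$-modules
$$r_{\eet}:\Hom(\Sp_i(\sa),\Lambda)\stackrel{\sim}{\to}H^i_{\eet}(X,\Lambda(i))$$
that sends the evaluation at $(H_0,\dots,H_i)$ to
$\{\ell_{H_1}/\ell_{H_0}\}\cup\dots\cup\{\ell_{H_i}/\ell_{H_0}\}$.
\item If $n$ is invertible in $C$ then, for every affinoid $S$ over $C$, there is a natural isomorphism
$$H^i_{\eet}(S\times X,\Z/n(i))\simeq\bigoplus_{j=0}^{i}
\Hom\big(\Sp_j(\sa),H^{i-j}_{\eet}(S,\Z/n(i-j))\big).$$
\end{enumerate}
\end{theorem}

By uniqueness, $r_{\eet}$ commutes with all projective transformations and all isometric
automorphisms of $C$ that preserve $\sa$. So (1) contains the main theorem of \cite{CDN2}. If $C$ has
characteristic $p$, then $\Z/p^m(i)$ means, as usual, $W_m\Omega^i_{\log}[-i]$. In that case (1)
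determines the global logarithmic de Rham--Witt forms on $X$, for instance on the Drinfeld space over
$\F_q((t))$; we say nothing about $H^1(X,W_m\Omega^i_{\log})$. Compactness of $\sa$ cannot be dropped,
see Remark \ref{necessary}.

For closed sets of hyperplanes rational over a $p$-adic field, the case $i=1$ of (1) is due to
Junger \cite{Jun}, who suggested that the higher groups should also have an explicit description;
see also Gekeler \cite{Gek} for the units on the Drinfeld space. The theorem of \cite{CDN2} has been
extended in another direction, to period domains, by Colmez--Dospinescu--Hauseux--Nizio\l\
\cite{CDHN} (with compact support) and by Pignon-Ywanne \cite{PY} (modulo $p$, by Poincar\'e duality).
The cohomology of $\so^\flat$ on the Drinfeld space is computed in \cite{BMR}, starting from that of
closed discs.

\medskip
\noindent{\em \'Etale cohomology at finite level.}
The space $X$ is the increasing union of the affinoids
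$$X_\eps:=\{z\in\PP^d_C:\ |\ell_H(z)|\geq\eps\|z\|\ \text{ for all }H\in\sa\},\qquad 0<\eps\leq1 .$$
Their cohomology modulo $p$ is infinite, already for a single hyperplane, where $X_\eps$ is a
polydisc. This is why the method of \cite{SS} does not apply as it stands. We determine exactly how
far one has to shrink $X_\eps$ to make the extra classes disappear.

Call a tuple $\sigma=(H_0,\dots,H_j)$ {\em $\eps$-dependent} if $\|\sum c_k\ell_{H_k}\|<\eps$ for some
$c_k\in C$ with $\max|c_k|=1$. Let $\OS_\eps$ be the exterior algebra of the group generated by the
differences $e_H-e_{H'}$ in $\bigoplus_{H\in\sa}\Z e_H$, divided by the elements
$$[\sigma]:=(e_{H_1}-e_{H_0})\wedge\dots\wedge(e_{H_j}-e_{H_0}),\qquad\sigma\ \ \eps\text{-dependent}.$$
This is the projective Orlik--Solomon algebra \cite{OS}, with linear dependence tested up to
precision $\eps$. For $n$ invertible in $C$, put
$$\rho_n:=|n|\,|p|^{1/(p-1)}\ \text{ if }|n|<1,\qquad\rho_n:=1\ \text{ if }|n|=1,$$
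and write $h(-):=\bigoplus_iH^i_{\eet}(-,\Z/n(i))$. In the next statement $\sa$ need not be compact.
In general $X_\eps$ is a compact subset of the Berkovich projective space, and $h(X_\eps)$ is the
direct limit of the rings attached to the finite subsets of $\sa$.

\begin{theorem}\label{main2}
Let $\sa$ be any nonempty set of hyperplanes, let $n$ be invertible in $C$, and let
$\delta\leq\eps\leq1$ be elements of $|C^*|$.
\begin{enumerate}
\item There is a natural surjective morphism of graded rings $\res_\eps:h(X_\eps)\to\OS_\eps/n$ that
sends $\{\ell_H/\ell_{H'}\}$ to $e_H-e_{H'}$.
\item If $\delta\leq\rho_n\eps$, then $e_H-e_{H'}\mapsto\{\ell_H/\ell_{H'}\}$ defines a morphism of rings
$\reg:\OS_\delta/n\to h(X_\eps)$, and the restriction map from $X_\delta$ to $X_\eps$ is the composition
$$h(X_\delta)\xrightarrow{\ \res_\delta\ }\OS_\delta/n\xrightarrow{\ \reg\ }h(X_\eps).$$
\item If $\delta>\rho_n\eps$, the restriction map does not factor through $\res_\delta$, even in degree $1$.
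\end{enumerate}
\end{theorem}

Thus the optimal constant depends neither on the dimension nor on the arrangement. If $|n|=1$, the
theorem says that $h(X_\eps)\simeq\OS_\eps/n$. For compact $\sa$ this module is free over $\Z/n$
(Corollary \ref{free}); for the Drinfeld space, freeness was recently proved by Gilles and Junger
\cite{GJ}. For $n$ invertible in $C$, Theorem \ref{main1} is obtained by letting $\eps$ tend to $0$.
Its proof shows, in all cases, that the ring $\bigoplus_iH^i_{\eet}(X,\Lambda(i))$ is
$\varprojlim_\eps\OS_\eps\otimes\Lambda$.

\medskip
\noindent{\em Proof of Theorem \ref{main2}.}
The starting point is the familiar fact that a principal unit on a disc acquires an $n$-th root once
the radius is multiplied by $\rho_n$. It follows that a homotopy parametrized by a disc of radius
$1/\rho_n$ does not change cohomology classes. This is a quantitative form of the pro-homotopy
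invariance studied in $K$-theory by Kerz, Saito and Tamme \cite{KST}. The difficulty is that every use
of this fact costs a factor $\rho_n$, so that a d\'evissage along a spectral sequence cannot be
expected to give the right constant.

We avoid this by proving a statement with no loss at all (Proposition \ref{laurent}): the cohomology
of a Laurent domain $\{z\in\B^d:|\ell_a(z)|\geq1\}$, where the $\ell_a$ are affine functions, is generated
by the symbols $\{\ell_a\}$ and by the cohomology of the polydisc with coordinates $z$ and $1/\ell_a$.
The proof is by deletion and restriction, as for finite arrangements \cite{OS}, always removing the
thinnest tube. It leaves an error which is homotopic to zero along a disc of radius only slightly
larger than $1$. This error is removed by a Nakayama lemma for homotopies (Proposition \ref{nakayama}).
A residue formula then takes us from Laurent domains to $X_\eps$, again without loss. Finally, the
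symbols are shown to be independent by taking residues along suitable tori. The use of residues and of
Orlik--Solomon algebras on the Drinfeld space goes back to de Shalit \cite{dS}, and the integration of
symbols against distributions to Iovita and Spiess \cite{IS}.

\medskip
\noindent{\em Notation and conventions.}
Analytic spaces are rigid analytic varieties over $C$. All radii belong to $|C^*|$, a dense and divisible
subgroup of $\mathbf R_{>0}$. We write $\B_r$ for the closed disc of radius $r$, $\B$ for $\B_1$, and
$\T$ for the circle $|w|=1$. The space $C^{d+1}$ and its dual carry the maximum norm.

Pullbacks are written as substitutions. Thus, if $\beta$ is a class on $S\times\B_r$ and $g$ is a function
bounded by $r$ on a space over $S$, then $\beta(g)$ is the pullback of $\beta$ to that space. Cup products
are written as products.

In Sections \ref{prelim}--\ref{limit} the integer $n$ is invertible in $C$, $\rho:=\rho_n$, and
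$h^i(S):=H^i_{\eet}(S,\Z/n(i))$. These groups are discrete for $S$ affinoid. The cohomology of $X$ has the
coarsest topology for which the restrictions to affinoids are continuous. Cohomology with coefficients in
$\Z_l(i)$ is continuous \'etale cohomology, topologized through its reductions modulo $l^m$. The groups
$\Hom(\Sp_i(\sa),\Lambda)$ have the topology of pointwise convergence.

\section{Preliminaries}\label{prelim}

\subsection{\'Etale cohomology}\label{facts}
For the spaces that we consider, the \'etale cohomology groups of Berkovich and of Huber agree
\cite[\S8.3]{Hub2}. We use the following properties. None of them requires $n$ to be prime to $p$.
\begin{enumerate}
\item An admissible covering by two open subsets gives a Mayer--Vietoris sequence.
\item If $W$ is a closed disc or $\PP^1$ and $f:S\times W\to S$ is the projection, the stalk of
${\rm R}^qf_*\mu_n$ at a Berkovich point of $S$ is $H^q_{\eet}(W_L,\mu_n)$, where $L$ is the completed
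algebraic closure of the residue field of that point \cite[\S5.3]{Ber}. In particular, the cohomology of
$S\times\PP^1$ is free over that of $S$, with basis $1,c_1(\so(1))$.
\item If $W$ is a closed disc over an algebraically closed complete extension of $C$, then
$H^1_{\eet}(W,\mu_n)=\so(W)^*/n$ and $H^q_{\eet}(W,\mu_n)=0$ for $q\geq2$ \cite[\S6.1]{Ber}.
\item Finite flat morphisms have trace maps, compatible with base change, and given on geometric fibres
by the sum with multiplicities \cite[\S5.4]{Ber}.
\item ({\em Overconvergence}) If an affinoid $W$ is, as a Berkovich space, the intersection of a decreasing
sequence of affinoid domains $W_k$, then $h(W)=\varinjlim_kh(W_k)$ \cite[\S4.3]{Ber}.
\item We have $\{c\}=0$ for $c\in C^*$. If invertible functions $u_1,\dots,u_j$ satisfy a nontrivial
relation $c_0+\sum c_ku_k=0$ with constant coefficients, then $\{u_1\}\cdots\{u_j\}=0$. Indeed, this class
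is pulled back from an affine algebraic variety over $C$ of dimension less than $j$. In particular
$\{u\}^2=0$.
\end{enumerate}

\subsection{Residues}
Let $S$ be an affinoid and $w$ the coordinate on $\PP^1$. Let $S\times\PP^1=D_+\cup D_-$ be an admissible
open covering such that $D_+$ does not meet $w=\infty$ and $D_-$ does not meet $w=0$. The Mayer--Vietoris
boundary $\partial$ sends $\{w\}$ to $\pm c_1(\so(1))$. All classes in its image vanish on the section
$w=0$, which lies in $D_+$. Hence the formula $\partial\alpha=\partial\{w\}\cdot\Res(\alpha)$ defines a map
$$\Res:h^i(D_+\cap D_-)\to h^{i-1}(S).$$

\begin{lemma}\label{residue}
{\rm a)} The map $\Res$ is right $h(S)$-linear and $\Res\{w\}=1$. It commutes with base change in $S$, and
with restriction to a covering by smaller $D_+$ and $D_-$.

{\rm b)} Every $\alpha\in h(S\times\T)$ can be written as
$$\alpha=\beta_+(w)+\beta_-(1/w)+\{w\}\beta_0,\qquad\beta_\pm\in h(S\times\B),\quad\beta_0\in h(S).$$
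\end{lemma}

\begin{proof}
Part a) restates the formal properties of $\partial$. For b), cover $\PP^1$ by $|w|\leq1$ and $|w|\geq1$.
Then $\alpha-\{w\}\Res(\alpha)$ is killed by $\partial$, so it comes from $h(D_+)\oplus h(D_-)$.
\end{proof}

\subsection{Homotopies}
For a space $S$ and $r\geq1$, set
$$N_r(S):=\{\beta(1)-\beta(0):\ \beta\in h(S\times\B_r)\}.$$
This is a graded ideal of $h(S)$. It is functorial in $S$ and decreases as $r$ grows. It contains
$\beta(x)-\beta(y)$ for all $x,y\in\so_C$, as one sees by considering $\beta(y+t(x-y))$. It is zero if $S$ is
a point, because discs are connected. Since $\Res$ commutes with base change, it maps $N_r(D_+\cap D_-)$
into $N_r(S)$.

\begin{lemma}\label{long}
If $S$ is an affinoid and $r\geq1/\rho$, then $N_r(S)=0$.
\end{lemma}

\begin{proof}
Tate twists are trivial over $C$, so we may use the coefficients $\mu_n$. Let $f_r:S\times\B_r\to S$ be the
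projection. By properties (2) and (3) of Section \ref{facts}, the zero section gives a decomposition
$${\rm R}f_{r*}\mu_n\simeq\mu_n\oplus{\rm R}^1f_{r*}\mu_n[-1],$$
compatible with restriction from $\B_r$ to $\B$. It suffices to show that this restriction is zero on the
second summand, for then every class on $S\times\B_r$ restricts on $S\times\B$ to a class that comes from $S$.
The map in question is a morphism of sheaves, so we can check this on stalks. A unit on $\B_{r,L}$ is a
constant multiple of a series $1+g$ with $g=\sum_{k\geq1}a_kT^k$ and $|a_k|r^k<1$. On $\B_L$ the supremum
of $|g|$ is less than $1/r\leq\rho$. The binomial series $(1+x)^{1/n}$ converges for $|x|<\rho$, so $1+g$ is an
$n$-th power on $\B_L$.
\end{proof}

The next lemma says that two independent homotopies can be traded for a longer one. It plays the role of
the multiplicativity of the unit filtration on symbols in \cite[\S4]{BK}.

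\begin{lemma}\label{square}
Let $S$ be an affinoid, $r\geq1$, and $\beta\in h(S\times\B_r^2)$. Then
$$\beta(1,1)-\beta(1,0)-\beta(0,1)+\beta(0,0)\in N_{r^{3/2}}(S).$$
\end{lemma}

\begin{proof}
Let $s\geq1$, $\gamma\in h(S\times\B_s)$, and let $P\in\so_C[T]$ be monic of degree $k$. Then $P$ defines a
finite flat map $\B_s\to\B_{s^k}$. The trace of $\gamma$ along it takes at $c\in\so_C$ the value
$\sum_{P(x)=c}\gamma(x)$, the roots being counted with multiplicity. Hence
\begin{equation}\label{trace}
\sum_{P(x)=c}\gamma(x)\ \text{ is independent of $c\in\so_C$ modulo $N_{s^k}(S)$}.
\end{equation}
Take $s=r$ and $P=T^2-(x+y)T$ with $x,y\in\so_C$, and compare $c=0$ with $c=-xy$. Writing $\equiv$ for
congruence modulo $N_{r^2}(S)$, we get
\begin{equation}\label{additive}
\gamma(x+y)+\gamma(0)\equiv\gamma(x)+\gamma(y).
\end{equation}

Replacing $\beta$ by $\beta(x,y)-\beta(x,0)-\beta(0,y)+\beta(0,0)$, we may assume that $\beta$ vanishes on both
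axes. By (\ref{additive}), the function $(x,y)\mapsto\beta(x,y)$ on $\so_C^2$ is then biadditive modulo
$N_{r^2}(S)$. Applying (\ref{additive}) to $\gamma(T)=\beta(T,cT)$ as well, we find
$$\beta(x,cy)+\beta(y,cx)\equiv0,\qquad x,y,c\in\so_C .$$
For $x=y=c=1$ this gives $2\beta(1,1)\equiv0$. For $y=1$ it shows that $\beta(x,c)$ depends only on $xc$
modulo $N_{r^2}(S)$.

Now apply (\ref{trace}) to $s=r^{1/2}$, $\gamma(T)=\beta(T,T^2)$ and $P=T^3$, comparing $c=1$ with $c=0$. We get
$\sum_{\zeta^3=1}\beta(\zeta,\zeta^2)\in N_{r^{3/2}}(S)$. Each of the three terms is congruent to $\beta(1,1)$.
So both $3\beta(1,1)$ and $2\beta(1,1)$ lie in $N_{r^{3/2}}(S)$, and so does their difference.
\end{proof}

\begin{proposition}[Nakayama lemma for homotopies]\label{nakayama}
Let $Z,Z_1,\dots,Z_q$ be affinoids and let
$$\Phi_S:\bigoplus_{k=1}^qh(S\times Z_k)\to h(S\times Z)$$
be additive maps, natural in the affinoid $S$. Suppose that there is $r>1$ such that
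$h(S\times Z)=\im\Phi_S+N_r(S\times Z)$ for all $S$. Then every $\Phi_S$ is surjective.
\end{proposition}

\begin{proof}
Let $\beta\in h(S\times\B_r\times Z)$. By the hypothesis for $S\times\B_r$, we can write
$\beta(x)=\Phi(\eta)(x)+\gamma(x,1)-\gamma(x,0)$ with $\gamma\in h(S\times\B_r^2\times Z)$. By naturality and
Lemma \ref{square},
$$\beta(1)-\beta(0)\in\Phi_S(\eta(1)-\eta(0))+N_{r^{3/2}}(S\times Z).$$
So the hypothesis holds with $r^{3/2}$ in place of $r$. After finitely many steps it holds with some
$r\geq1/\rho$, and we conclude by Lemma \ref{long}.
\end{proof}

\section{Orlik--Solomon algebras and symbol maps}

\subsection{Orlik--Solomon algebras at finite precision}
For the purpose of induction we allow any nonempty family $(\ell_a)_{a\in A}$ of linear forms on $C^{d+1}$,
of arbitrary norms and possibly zero, and any $\eps\in|C^*|$. Let $E(A)$ be the exterior algebra of the
subgroup of $\bigoplus_a\Z e_a$ generated by the differences $e_a-e_{a'}$. For $\sigma\in A^{j+1}$, define
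$[\sigma]\in E^j(A)$ and $\eps$-dependence as in the introduction, with $[\sigma]=1$ if $j=0$. We have
$[\sigma]\wedge(e_a-e_{\sigma_0})=[\sigma,a]$, and $(\sigma,a)$ is $\eps$-dependent if $\sigma$ is. So the
$[\sigma]$ with $\sigma$ $\eps$-dependent span an ideal. We denote the quotient by $\OS_\eps=\OS_\eps(A)$. It
vanishes in degrees larger than $d$.

\begin{definition}
A {\em $\delta$-frame} of dimension $j$ is a tuple $v=(v_0,\dots,v_j)$ of vectors of $C^{d+1}$, of norm at
most $1$, such that, for every $a\in A$, the number $m_a:=\max_k|\ell_a(v_k)|$ is larger than $\delta$ and is
attained at a single index $k(a)$. The map $a\mapsto k(a)$ induces a linear form
$$f_v:E^j(A)\to E^j(\{0,\dots,j\})=\Z\cdot[0,\dots,j]\simeq\Z .$$
\end{definition}

\begin{lemma}\label{kills}
If $v$ is a $\delta$-frame, then $f_v$ factors through $\OS^j_\delta$.
\end{lemma}

\begin{proof}
If $f_v[a_0,\dots,a_j]\neq0$, the indices $k(a_q)$ are distinct. Let $g=\sum c_q\ell_{a_q}$ with $\max|c_q|=1$,
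and choose $q$ with $|c_q|m_{a_q}$ maximal. In the sum defining $g(v_{k(a_q)})$, the term of index $q$ is
strictly larger than the others. Hence $\|g\|\geq|c_q|m_{a_q}>\delta$, and the tuple is not $\delta$-dependent.
\end{proof}

\begin{proposition}\label{frames}
Let $A$ be finite, let $M$ be an abelian group, and let $\xi\in E^j(A)\otimes M$ have nonzero image in
$\OS_\eps^j\otimes M$. For every $\delta<\eps$ there is a $\delta$-frame $v$ with $f_v(\xi)\neq0$ in $M$.
\end{proposition}

\begin{proof}
We argue by induction on $|A|$, for all $j$ and all ambient dimensions. Increasing $\delta$, we may assume
that every $\eps$-dependent $(j+1)$-tuple is $\delta$-dependent. Since $\OS_\eps\neq0$, we have
$\|\ell_a\|\geq\eps$ for all $a$. If $j=0$, take $v_0$ of norm $1$ with $|\ell_a(v_0)|=\|\ell_a\|$ for all $a$. This
is possible because the residue field is infinite.

Let $j\geq1$, so that $|A|\geq2$. Choose $b\in A$ with $s:=\|\ell_b\|$ maximal. After an isometry, $\ell_b$ is a
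multiple of the last coordinate. Let $e$ be the last basis vector and $H=\ker\ell_b$. Let $A'$ be the family
$(\ell_a)_{a\neq b}$ and $A''$ the family $(\ell_a|_H)_{a\neq b}$. Given a $\delta$-frame for $A'$ or for $A''$,
choose $c\in C$ with $\delta<|c|s<\min(\eps,\min_{a\neq b}m_a)$ and put $y=ce$. By the maximality of $s$,
\begin{equation}\label{small}
\|y\|\leq1,\qquad|\ell_b(y)|>\delta,\qquad|\ell_a(y)|<m_a\ \text{ for }a\neq b .
\end{equation}
Fix $o\neq b$ in $A$ and write $\xi=\xi'+\xi''\wedge(e_b-e_o)$ with $\xi',\xi''\in E(A')\otimes M$.

{\em The case where $\xi''\neq0$ in $\OS_\eps(A'')\otimes M$.} By induction there is a $\delta$-frame
$v''=(v_0,\dots,v_{j-1})$ in $H$ with $f_{v''}(\xi'')\neq0$. By (\ref{small}), $v=(v_0,\dots,v_{j-1},y)$ is a
$\delta$-frame for $A$, with $k(b)=j$ and the other $k(a)$ unchanged. Therefore $f_v(\xi')=0$ and
$f_v(\xi)=f_{v''}(\xi'')\neq0$.

{\em The case where $\xi''=0$ in $\OS_\eps(A'')\otimes M$.} If $\tau$ is $\eps$-dependent for $A''$, then
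$(\tau,b)$ is $\eps$-dependent for $A$: subtract a multiple of $\ell_b$ from the given combination so as to kill
its last coefficient, noting that the multiplier lies in $\so_C$. Moreover
$$[\tau]\wedge(e_b-e_o)=[\tau,b]+[\tau]\wedge(e_{\tau_0}-e_o).$$
So $\xi$ has the same image in $\OS_\eps(A)\otimes M$ as some $\xi_1\in E^j(A')\otimes M$, and $\xi_1$ is nonzero in
$\OS_\eps(A')\otimes M$. By induction there is a $\delta$-frame $v$ for $A'$ with $f_v(\xi_1)\neq0$. If
$\max_k|\ell_b(v_k)|\leq\delta$, replace $v_0$ by $v_0+y$. Then multiply the $v_k$ by constants of absolute value
slightly less than $1$, so that the nonzero numbers $|\ell_b(v_k)|$ become distinct. By (\ref{small}), these
operations do not change $k(a)$ for $a\neq b$, and they turn $v$ into a $\delta$-frame for $A$. By Lemma
\ref{kills} and our choice of $\delta$, we have $f_v(\xi)=f_v(\xi_1)\neq0$.
\end{proof}

\subsection{Generalized Steinberg modules}\label{steinberg}
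Let $\sa$ be a nonempty compact set of hyperplanes, consider the family $(\ell_H)_{H\in\sa}$, and let
$\eps\leq1$. Call $H$ and $H'$ {\em $\eps$-close} if $(H,H')$ is $\eps$-dependent, that is, if
$\|\ell_H-c\ell_{H'}\|<\eps$ for some $c\in\so_C^*$. This is an equivalence relation with open classes, so
some finite subset $A_\eps\subset\sa$ meets all classes. Replacing a hyperplane by an $\eps$-close one does not
affect the inequality $|\ell_H(z)|\geq\eps\|z\|$, the $\eps$-dependence of a tuple, or the condition defining
$\eps$-frames. Moreover $e_H-e_{H'}=0$ in $\OS_\eps$ for $\eps$-close $H,H'$. Hence $X_\eps$, $\OS_\eps$ and the
$\eps$-frames are the same for $\sa$ and for any subset containing $A_\eps$. In particular, Proposition
\ref{frames} holds for $\sa$.

\begin{corollary}\label{free}
The groups $\OS^i_\eps$ are free of finite rank, and $\Sp_i(\sa)=\varinjlim_{\eps\to0}\Hom(\OS^i_\eps,\Z)$.
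Hence, for every abelian group $M$,
$$\Hom(\Sp_i(\sa),M)\simeq\varprojlim_\eps\,\OS^i_\eps\otimes M,$$
and the evaluation at $\sigma$ corresponds to $[\sigma]$.
\end{corollary}

\begin{proof}
The group $\OS^i_\eps$ is finitely generated, and it is torsion-free by Proposition \ref{frames} with $M=\Z$.

Let $\partial$ be the derivation of the exterior algebra on the $e_H$ such that $\partial e_H=1$. It is exact,
its kernel is $E(\sa)$, and $[\sigma]=\partial(e_{H_0}\wedge\dots\wedge e_{H_i})$. So the linear forms on $E^i(\sa)$
are the alternating functions on $\sa^{i+1}$ satisfying (\ref{cocycle}). A function that satisfies
(\ref{cocycle}) and vanishes on tuples with a repeated entry is alternating: apply (\ref{cocycle}) to
$(\dots,H,H',H,\dots)$. Thus $\Hom(\OS^i_\eps,\Z)$ is the group of functions that satisfy (\ref{cocycle}) and vanish
on $\eps$-dependent tuples. Such a function depends only on the $\eps$-closeness classes of its arguments, so it
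lies in $\Sp_i(\sa)$. Conversely, the sets of $\eps$-dependent tuples are compact, and their intersection is the
set of linearly dependent tuples. Therefore
\begin{equation}\label{nbhd}
\begin{gathered}
\text{every neighborhood of the set of linearly dependent tuples}\\
\text{contains all $\eps$-dependent tuples, for $\eps$ small enough.}
\end{gathered}
\end{equation}
It remains to apply this to the zero set of an element of $\Sp_i(\sa)$.
\end{proof}

\subsection{Symbol maps}
Let $(\ell_a)_{a\in A}$ be a nonempty finite family of nonzero linear forms, or the family attached to a compact
set $\sa$, and let $X_\eps$ be defined by the inequalities $|\ell_a(z)|\geq\eps\|z\|$. It is a finite intersection
of closed polydiscs, or is empty, so it is an affinoid. Since $\{u\}^2=0$, there is a morphism of rings
$$E(A)\to h(X_\eps),\quad\xi\mapsto\{\xi\},\qquad\{e_a-e_{a'}\}:=\{\ell_a/\ell_{a'}\}.$$
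A $\delta$-frame $v$ of dimension $j$ defines a map
$$\varphi_v:\T^j\to X_\delta,\qquad(t_1,\dots,t_j)\mapsto[v_0+t_1v_1+\dots+t_jv_j].$$
Let $\Res_v:h^i(S\times X_\delta)\to h^{i-j}(S)$ be $\varphi_v^*$ followed by the residues in $t_1,\dots,t_j$, in this
order. It is right $h(S)$-linear and commutes with base change in $S$.

\begin{lemma}\label{symbols}
{\rm a)} If $\delta\leq\eps$ and $\sigma$ is $\delta$-dependent, then $\{[\sigma]\}\in N_{\eps/\delta}(X_\eps)$.

{\rm b)} Let $v$ be a $\delta$-frame of dimension $j$. Then $\Res_v$ vanishes on $N_1(X_\delta)$. For
$\xi\in E^i(A)$, the class $\Res_v\{\xi\}$ is $f_v(\xi)$ if $i=j$, and $0$ otherwise.
\end{lemma}

\begin{proof}
a) Let $\sigma=(a_0,\dots,a_j)$ and let $g=\sum c_k\ell_{a_k}$, with $\|g\|<\delta$ and $c_q=1$ for some $q$. The form
$\ell_{a_q}-tg$ does not vanish on $X_\eps\times\B_{\eps/\delta}$. Substituting it for $\ell_{a_q}$, at the place $q$ of
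the symbol $\{[\sigma]\}$, gives a class on $X_\eps\times\B_{\eps/\delta}$ whose value at $t=0$ is $\{[\sigma]\}$. At $t=1$
the forms are linearly dependent, so the value is $0$ by property (6) of Section \ref{facts}.

b) Residues preserve the ideals $N_1$, and $N_1$ of a point is zero. This proves the first claim. The cohomology of
a point is concentrated in degree $0$, which settles the case $i\neq j$. Put $t_0=1$. On $\T^j$ we have
$\ell_a(\sum t_kv_k)=c_at_{k(a)}(1+g_a)$, with $c_a\in C^*$ and $|g_a|<1$. The class $\{1+tg_a\}$ shows that
$\{1+g_a\}\in N_1(\T^j)$. So, for $i=j$, the class $\varphi_v^*\{\xi\}$ is congruent to $f_v(\xi)\{t_1\}\cdots\{t_j\}$
modulo $N_1(\T^j)$, and its iterated residue is $f_v(\xi)$.
\end{proof}

\section{The \'etale cohomology of complements of tubes}

In this section we prove Theorem \ref{main2}. Its first two parts will follow from the next statement, in which
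the tubes may have different radii and the kernel of $\res_\eps$ is identified.

\begin{theorem}\label{finite}
Let $(\ell_a)_{a\in A}$ be a nonempty finite family of nonzero linear forms.
\begin{enumerate}
\item The symbol map induces an isomorphism $\OS_\eps/n\stackrel{\sim}{\to}h(X_\eps)/N_1(X_\eps)$. We denote by
$\res_\eps:h(X_\eps)\to\OS_\eps/n$ the resulting surjection.
\item If $\delta\leq\rho\eps$, the symbol map induces a morphism $\reg:\OS_\delta/n\to h(X_\eps)$, and
$\alpha|_{X_\eps}=\reg(\res_\delta\alpha)$ for all $\alpha\in h(X_\delta)$.
\end{enumerate}
\end{theorem}

\subsection{Laurent domains}
In this subsection only, $(\ell_a)_{a\in A}$ is a finite, possibly empty, family of {\em affine} functions on $\B^d$,
$d\geq0$. Set
$$Y:=\{z\in\B^d:\ |\ell_a(z)|\geq1\text{ for all }a\},\qquad
\iota:Y\to\B^d\times\B^A,\quad z\mapsto(z,(1/\ell_a(z))_a).$$
We say that the family is {\em good} if, for every affinoid $S$, the ring $h(S\times Y)$ is generated by
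$\iota^*h(S\times\B^d\times\B^A)$ and the classes $\{\ell_a\}$. This property is invariant under affine automorphisms
of $\B^d$.

\begin{lemma}\label{generic}
There is a finite union $\Sigma$ of affine hyperplanes in $\mathbf R^A$ such that the family $(\lambda_a\ell_a)_a$,
$\lambda_a\in C^*$, is good whenever $(\log|\lambda_a|)_a\notin\Sigma$.
\end{lemma}

\begin{proof}
We argue by induction on $|A|$, for all $d$. There is nothing to prove if $A$ or $Y$ is empty, so we may assume that
the supremum norms $s_a$ of the $\ell_a$ are nonzero. Let $\Sigma$ consist of
\begin{itemize}
\item the hyperplanes $|\lambda_a|s_a=1$ and $|\lambda_a|s_a=|\lambda_{a'}|s_{a'}$, for $a\neq a'$;
\item for each $b\in A$, the preimage of the exceptional set of $(\ell_a)_{a\neq b}$;
\item for each $b\in A$ such that $\ell_b$ has a zero on $\B^d$, the preimage of the exceptional set of the
restriction of $(\ell_a)_{a\neq b}$ to $\{\ell_b=0\}\simeq\B^{d-1}$.
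\end{itemize}
Fix $\lambda$ outside $\Sigma$ and rename $\lambda_a\ell_a$ as $\ell_a$. If some $s_a<1$, then $Y$ is empty. So assume
that the $s_a$ are distinct and larger than $1$, and let $s_b$ be the largest. Let $Y'$ be the domain attached to the
good family $(\ell_a)_{a\neq b}$. If $\ell_b$ has no zero on $\B^d$, then $|\ell_b|=s_b$ everywhere, so $Y=Y'$ and we are
done.

Otherwise we may assume that $\ell_b$ is a multiple of the last coordinate. We use as coordinates
$y=(z_1,\dots,z_{d-1})$ and $w=\ell_b$, so that $|w|\leq s_b$. For $a\neq b$, write
$$\ell_a=\ell_a''(y)+c_aw,\qquad|c_a|\leq s_a/s_b<1 .$$
Let $Y''\subset\B^{d-1}$ be the domain attached to the good family $(\ell''_a)_{a\neq b}$. Choose $r$ with
$1<r\leq s_b$ and $|c_a|r<1$ for all $a\neq b$. Then
\begin{equation}\label{product}
Y'\cap\{|w|\leq r\}=Y''\times\B_r .
\end{equation}
In particular $Y'$ is covered by $Y$ and $Y''\times\B$, and their intersection is $Z:=Y''\times\T$.

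{\em Step 1: restriction to $w=0$ is a surjection $h(S\times Y')\to h(S\times Y'')$, for every $S$.} Indeed, the map
$(y,w)\mapsto(y,(1/\ell_a)_{a\neq b})$ extends to $Y'$ the map $\iota$ of $Y''$, and $\{\ell_a\}$ extends $\{\ell''_a\}$.
So all the generators of $h(S\times Y'')$ extend.

{\em Step 2: the map
\begin{gather*}
\Phi_S:h(S\times Y''\times\B)\oplus h(S\times Y'\times\B)\oplus h(S\times Y')\to h(S\times Z),\\
(\beta_+,\beta_-,\beta_0)\mapsto\beta_+(y,w)+\beta_-(y,w,1/w)+\{w\}\beta_0(y,w),
\end{gather*}
is surjective.} Let $\alpha\in h(S\times Z)$. By Lemma \ref{residue} b), over the base $S\times Y''$, and by Step 1, for
$S\times\B$ and for $S$, there are $\beta_+,\beta_-,\beta_0$ such that
$$\alpha=\beta_+(y,w)+\beta_-(y,0,1/w)+\{w\}\beta_0(y,0).$$
By (\ref{product}), the class
$$\gamma(t):=\beta_-(y,tw,1/w)+\{w\}\beta_0(y,tw)$$
is defined on $S\times Z\times\B_r$. We have
$\Phi_S(\beta_+,\beta_-,\beta_0)-\alpha=\gamma(1)-\gamma(0)\in N_r(S\times Z)$. So Proposition \ref{nakayama} applies.

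{\em Step 3: conclusion.} Let $\alpha\in h(S\times Y)$ and write $\alpha|_{S\times Z}=\Phi_S(\beta_+,\beta_-,\beta_0)$. The
class $\alpha-\beta_-(z,1/\ell_b)-\{\ell_b\}\beta_0(z)$ on $S\times Y$ agrees with $\beta_+$ on $S\times Z$. By
Mayer--Vietoris, it is the restriction of some $\alpha'\in h(S\times Y')$. Thus
$$\alpha=\alpha'(z)+\beta_-(z,1/\ell_b)+\{\ell_b\}\beta_0(z).$$
We conclude by applying the goodness of $(\ell_a)_{a\neq b}$ to $\alpha'$ and $\beta_0$, over the base $S$, and to
$\beta_-$, over the base $S\times\B$.
\end{proof}

\begin{proposition}\label{laurent}
Every finite family of affine functions is good.
\end{proposition}

\begin{proof}
Let $Y_\lambda$ and $\iota_\lambda$ be attached to $(\lambda_a\ell_a)_a$. By overconvergence, a given class on $S\times Y$
extends to $S\times Y_\lambda$ when the $|\lambda_a|$ are larger than $1$ and close enough to $1$. We can choose such a
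$\lambda$ outside $\Sigma$. It remains to note that $\iota_\lambda|_Y$ factors through $\iota$ and that
$\{\lambda_a\ell_a\}=\{\ell_a\}$.
\end{proof}

\subsection{Passage to projective space}
We return to a nonempty finite family of nonzero linear forms on $C^{d+1}$.

\begin{proposition}\label{generation}
Let $S$ be an affinoid and $\alpha\in h(S\times X_\delta)$. There are finitely many $\gamma_k\in h(S)$ and $\xi_k\in E(A)$
such that, for all $\eps\geq\delta$,
$$\alpha|_{S\times X_\eps}\equiv\sum_k\gamma_k\{\xi_k\}\pmod{N_{\eps/\delta}(S\times X_\eps)}.$$
\end{proposition}

\begin{proof}
We omit the factor $S$ from the notation. Consider the Laurent domain
$$Y_\eps:=\{x\in\B_{1/\eps}^{d+1}:\ |\ell_a(x)|\geq1\text{ for all }a\}$$
and the projection $\pi:Y_\eps\to X_\eps$, $x\mapsto[x]$. Fix $o\in A$, represent the points of $X_\eps$ by vectors $z$ with
$\ell_o(z)=1$, and put $w=\ell_o(x)$, so that $x=wz$. Then $(\pi,w)$ identifies $Y_\eps$ with the intersection of the open
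subsets
$$D_+:=\{|w|\,\|z\|\leq1/\eps\},\qquad D_-:=\{|w\,\ell_a(z)|\geq1\text{ for all }a\}$$
of $X_\eps\times\PP^1$, the second of which contains $w=\infty$. They cover $X_\eps\times\PP^1$, because
$|\ell_a(z)|\geq\eps\|z\|$. The functions $u_a:=1/\ell_a(x)$ extend to $D_-$.

By Proposition \ref{laurent}, on $Y_\delta$ we have $\pi^*\alpha=\sum_k\beta_k(x,u)s_k$, where
$\beta_k\in h(\B^{d+1}_{1/\delta}\times\B^A)$ and each $s_k$ is a product of classes
$\{\ell_a(x)\}=\{w\}+\pi^*\{\ell_a/\ell_o\}$. Since $\{w\}^2=0$, there are $\xi_k\in E(A)$ such that
$$\{w\}\,\pi^*\alpha=\sum_k\{w\}\,\beta_k(x,u)\,\pi^*\{\xi_k\}.$$
Restrict this identity to $Y_\eps\subset Y_\delta$ and take residues. By Lemma \ref{residue} a),
$$\alpha|_{X_\eps}=\sum_k\Res\big(\{w\}\beta_k(x,u)\big)\{\xi_k\}.$$
Let $r=\eps/\delta$. It suffices to show that the $k$-th residue is congruent to $\gamma_k:=\beta_k(0,0)$ modulo
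$N_r(X_\eps)$.

The class $\beta_k(tx,u)$ is defined on $Y_\eps\times\B_r$, so we may replace $\beta_k(x,u)$ by $\beta_k(0,u)$. Now
$\{w\}\beta_k(0,u)$ is defined on all of $D_-\setminus\{w=\infty\}$. So its residue can be computed with the covering
$(X_\eps\times\mathbb A^1,D_-)$, and then with the smaller covering $(X_\eps\times\mathbb A^1,D'_-)$, where
$D_-'\subset D_-$ is defined by $|u_a|\leq1/r$ for all $a$. The class $\beta_k(0,tu)$ is defined on $D'_-\times\B_r$, so we
may replace $\beta_k(0,u)$ by $\gamma_k$. Finally $\Res(\{w\}\gamma_k)=\gamma_k$.
\end{proof}

\subsection{The factorization and its optimality}

\begin{proof}[Proof of Theorem \ref{finite}]
(1) The map is well defined by Lemma \ref{symbols} a) and surjective by Proposition \ref{generation}, both with
$\delta=\eps$. Let $\xi\in E^j(A)/n$ and suppose that $\{\xi\}=\beta(1)-\beta(0)$ with $\beta\in h(X_\eps\times\B)$. By
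overconvergence, there is $\delta<\eps$ such that $\beta$ extends to $X_\delta\times\B$ and the identity holds on $X_\delta$.
By Lemma \ref{symbols} b), $f_v(\xi)=0$ for all $\delta$-frames $v$ of dimension $j$. By Proposition \ref{frames}, $\xi$ is
zero in $\OS_\eps/n$.

(2) We have $N_{\eps/\delta}(X_\eps)=0$ by Lemma \ref{long}. So $\reg$ is well defined, by Lemma \ref{symbols} a).
Proposition \ref{generation} gives a single $\xi\in E(A)/n$ such that $\alpha\equiv\{\xi\}$ modulo $N_1(X_\delta)$ and
$\alpha|_{X_\eps}=\{\xi\}$. The first relation says that $\res_\delta\alpha$ is the class of $\xi$, so the second is the
desired formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The ideals $N_1$ and the symbols are functorial. So the maps $\res$ and $\reg$ are compatible with changes of the radii
and with inclusions of finite subsets $A\subset\sa$. Parts (1) and (2) follow from Theorem \ref{finite} by passing to
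the direct limit over $A$.

For (3), assume that $\rho\eps<\delta\leq\eps$, which forces $|n|<1$. After an isometry, $z_0=0$ is one of the
hyperplanes. Choose $c\in C$ with $\rho\eps<|c|<\delta$ and put $u=1+cz_1/z_0$. Let $A$ be any finite subset of $\sa$
containing the hyperplane $z_0=0$. It suffices to show that, for the affinoids attached to $A$, we have
$\res_\delta\{u\}=0$ and $\{u\}|_{X_\eps}\neq0$. The first point is clear: $1+tcz_1/z_0$ is invertible on $X_\delta\times\B$.

Since the residue field is infinite, there is $x\in C^{d+1}$, with $|x_0|=\eps$ and $|x_k|=1$ for $k\geq1$, such that each
$|\ell_H(x)|$, $H\in A$, is the maximum of the absolute values of its $d+1$ terms. Then $|\ell_H(x)|\geq\eps$. So the open
disc formed by the points $[x_0/(1+t):x_1:\dots:x_d]$, $|t|<1$, lies in $X_\eps$. On this disc, $u$ is a constant multiple
of $1+c't$, with $|c'|=|c|/\eps>\rho$. The binomial coefficient $\binom{1/n}{k}$ has absolute value $|n|^{-k}|k!|^{-1}$, so
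the series $(1+c't)^{1/n}$ has radius of convergence $\rho/|c'|<1$. Hence $u$ is not an $n$-th power on $X_\eps$, and
$\{u\}|_{X_\eps}\neq0$ by the Kummer sequence.
\end{proof}

\section{Integral $p$-adic \'etale cohomology of compact arrangements}\label{limit}

Let $\sa$ be nonempty and compact. The function $z\mapsto\min_H|\ell_H(z)|/\|z\|$ is continuous on the Berkovich projective
space and vanishes exactly on the union of the hyperplanes. So the $X_\eps$ form an admissible covering of $X$.

\begin{proof}[Proof of Theorem \ref{main1}, for $n$ and $l$ invertible in $C$]
Let $S$ be an affinoid. The maps $\reg$ define a morphism of inverse systems
\begin{equation}\label{towers}
\OS_{\rho\eps}\otimes h(S)\to h(S\times X_\eps).
\end{equation}
By Proposition \ref{generation} and Lemma \ref{long}, its image contains the image of $h(S\times X_{\rho\eps})$. So the
cokernels form a pro-zero system.

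Suppose that $\xi=\sum_j\xi_j$, with $\xi_j\in E^j(\sa)\otimes h(S)$, maps to zero in $h(S\times X_\eps)$. Applying $\Res_v$
and using Lemma \ref{symbols} b), we get $f_v(\xi_j)=0$ for all $\eps$-frames $v$ of dimension $j$. By Proposition
\ref{frames}, with $M=h(S)$, the element $\xi$ is zero in $\OS_{\eps'}\otimes h(S)$ whenever $\eps<\eps'\leq 1$. So the kernels
form a pro-zero system as well.

Thus (\ref{towers}) is an isomorphism of pro-objects. The transition maps on the left are surjective, so both sides have
vanishing ${\rm R}^1\varprojlim$. We obtain topological isomorphisms
$$h(S\times X)\simeq\varprojlim_\eps h(S\times X_\eps)\simeq\varprojlim_\eps\,\OS_\eps\otimes h(S)
\simeq\bigoplus_j\Hom(\Sp_j(\sa),h(S)),$$
the last one by Corollary \ref{free}. This proves (2). Taking for $S$ a point, we get the isomorphism in (1) for
$\Lambda=\Z/n$, together with its compatibility with products.

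These isomorphisms are compatible when $n=l^m$ varies. Hence the systems $(H^q_{\eet}(X,\Z/l^m(i)))_m$ have surjective
transition maps for all $q$, and the case $\Lambda=\Z_l$ follows by passing to the limit. Uniqueness holds because the
$[\sigma]$ span a dense submodule of $\varprojlim_\eps\OS^i_\eps\otimes\Lambda$.
\end{proof}

\begin{remark}\label{necessary}
Let $C$ have mixed characteristic, and let $U\subset\PP^d_C$ be a nonempty admissible open subset that meets no
hyperplane of some set $\sa$. If the groups $H^1_{\eet}(U,\Z/p^m(1))$ are all compact, as they are in Theorem \ref{main1},
then $\sa$ is relatively compact. Indeed, choose affine coordinates $x$ whose unit polydisc $\B^d$ lies in $U$. Each
$H\in\sa$ has an equation $1+a_H\cdot x$ with $\|a_H\|<1$. If $(1+a_H\cdot x)/(1+a_{H'}\cdot x)$ is a $p^m$-th power on
$\B^d$, a comparison of linear terms gives $\|a_H-a_{H'}\|\leq|p|^m$. The symbols have finite image in the discrete group
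$H^1_{\eet}(\B^d,\Z/p^m(1))$, for every $m$. So the set of the $a_H$ is totally bounded.
\end{remark}

\section{The case of equal characteristic}

Let now $C$ have characteristic $p>0$. It remains to prove Theorem \ref{main1} (1) for $\Lambda=\Z/p^m$. The case
$\Lambda=\Z_p$ follows by passing to the limit, since $\Z/p^m(i)$ has no cohomology in degree $i-1$.

\subsection{Logarithmic forms}
Let $S$ be a smooth affinoid, with algebra $R$. The ring $R$ is regular and finite over $R^p$, and $C$ is perfect. So the
modules of absolute differentials $\Omega^i_R$ are the usual Banach modules of analytic forms. Let
$h^i_m(S)\subset W_m\Omega^i_R$ be the group of de Rham--Witt forms that are, \'etale locally on $\operatorname{Spec}R$, sums
of products of the forms $\{u\}:=\dlog[u]$. By definition,
$$H^i_{\eet}(X,\Z/p^m(i))=\varprojlim_\eps h^i_m(X_\eps).$$
We use the following facts. See \cite{Ill}, \cite[\S1]{CSS} for smooth varieties, and \cite[\S2]{Shi}, \cite[\S\S2, 4]{Mor}
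for the generality needed here.
\begin{enumerate}
\item The group $h^i_m(S)$ is the kernel of $1-F:W_m\Omega^i_R\to W_m\Omega^i_R/dV^{m-1}\Omega_R^{i-1}$. For $m=1$ it is
the group of closed forms fixed by the Cartier operator $\mathsf C$.
\item The $W_m(R)$-linear maps $p^{m-1}:\Omega^i_R\to W_m\Omega^i_R$ and $W_m\Omega^i_R\to W_{m-1}\Omega^i_R$ induce an exact
sequence $0\to h^i_1(S)\to h^i_m(S)\to h^i_{m-1}(S)$.
\item The ring $W_m(R)$ is noetherian, its Frobenius endomorphism $\varphi$ is finite, and $W_m\Omega^i_R$ is a finite
$W_m(R)$-module.
\end{enumerate}
With the product topology, $W_m(R)$ is a complete Tate ring. So its finite modules have a canonical complete topology,
with a basis of open subgroups, in which all submodules are closed \cite[\S2]{Hub1}. This topology does not change if we
let $W_m(R)$ act through $\varphi^m$. For that action, $d$ is linear and $F$ is $\varphi$-semilinear. Hence $d$ and $F$ are
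continuous, $h^i_m(S)$ is closed in $W_m\Omega^i_R$, and $u\mapsto\{u\}$ is continuous. In the same way, $\mathsf C$ is
continuous on closed forms. Property (6) of Section \ref{facts} still holds, because $W_m\Omega^j$ vanishes on smooth
varieties over $C$ of dimension less than $j$.

In the rest of this subsection, $h:=\bigoplus_ih^i_1$ and all affinoids are smooth. We define $N_r$ and good families as
before. Lemma \ref{long} is replaced by an estimate.

\begin{lemma}\label{schwarz}
For every $S$ there is a constant $c_S$ with the following property. If $k\geq0$, $r\geq1$, and
$\gamma\in h(S\times\B_r^k)$ restricts to zero on each hyperplane $t_q=0$, then $\|\gamma(1,\dots,1)\|\leq c_Sr^{-k}$.
In particular, the elements of $N_r(S)$ have norm at most $c_S/r$.
\end{lemma}

\begin{proof}
The operator $\mathsf C$ is continuous and $p^{-1}$-linear, so there is $c$ such that
$\|\mathsf C\omega\|\leq c\|\omega\|^{1/p}$ for all closed forms $\omega$ on $S$. Hence $h(S)$ is bounded, say by $c_S$. The
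function $t\mapsto\gamma(t)$ is a power series $\sum\gamma_\nu t^\nu$ with coefficients in $\bigoplus_i\Omega^i_R$. It
converges on $\B_r^k$, and its values at $C$-points lie in $h(S)$. By Cauchy's inequalities,
$\|\gamma_\nu\|\leq c_Sr^{-|\nu|}$. Finally $\gamma_\nu=0$ unless all $\nu_q\geq1$.
\end{proof}

\begin{lemma}\label{transfer}
Lemmas \ref{symbols} {\rm b)} and \ref{generic} hold for $h$, and the maps $\Res_v$ are continuous.
\end{lemma}

\begin{proof}
A form on $S\times\T$ is a convergent sum of components $w^k(\eta_k+\dlog w\wedge\eta'_k)$ of weight $k\in\Z$, where
$\eta_k,\eta'_k$ are forms on $S$. The operator $d$ preserves weights. The operator $\mathsf C$ sends closed forms of weight
$k$ to forms of weight $k/p$, and to zero if $p\nmid k$. So, if the form lies in $h(S\times\T)$, then so do its parts of
positive, negative and zero weight. The first two extend to the discs $|w|\leq1$ and $|w|\geq1$ respectively, and
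$\eta_0,\eta'_0\in h(S)$. Thus Lemma \ref{residue} holds on $S\times\T$, with the continuous residue $\eta_0'$. This is all
that the proof of Lemma \ref{symbols} b) requires.

Next we prove Proposition \ref{nakayama}, assuming that the $\Phi_S$ are continuous. Let $\alpha_0\in h(S\times Z)$. We
construct elements $\alpha_k$ of the target and $\beta_k$ of the source of $\Phi_{S\times\B_r^k}$, all vanishing on the
hyperplanes $t_q=0$, $q\leq k$, such that
$$\alpha_k=\Phi(\beta_k)+\alpha_{k+1}|_{t_{k+1}=1}.$$
Given $\alpha_k$, the hypothesis provides such an identity with $\alpha_{k+1}|_{t_{k+1}=0}=0$. We obtain the other vanishing
conditions by applying to it the commuting projectors $\gamma\mapsto\gamma-\gamma|_{t_q=0}$, $q\leq k$, which fix $\alpha_k$
and commute with $\Phi$. By Lemma \ref{schwarz}, $\alpha_k(1,\dots,1)$ and $\beta_k(1,\dots,1)$ tend to $0$. Therefore
$\alpha_0=\Phi_S(\sum_k\beta_k(1,\dots,1))$.

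The proof of Lemma \ref{generic} uses only Lemma \ref{residue} b), Proposition \ref{nakayama} for a continuous $\Phi$, and
the gluing of two classes that agree on an intersection. The last property holds because $h$ is a sheaf.
\end{proof}

\subsection{Logarithmic forms on $X$}

\begin{proof}[Proof of Theorem \ref{main1} for $\Lambda=\Z/p^m$]
By Corollary \ref{free}, $\Hom(\Sp_i(\sa),\Z/p^m)$ is the compact group $M_m:=\varprojlim_\delta\OS^i_\delta/p^m$.

{\em Construction of $r_{\eet}$.} The map $\sa^{i+1}\to h^i_m(X_\eps)$, $\sigma\mapsto\{[\sigma]\}$, is continuous and vanishes
on linearly dependent tuples. By (\ref{nbhd}), the symbol map $E^i(\sa)\to h^i_m(X_\eps)$ factors, modulo any given open
subgroup, through some $\OS_\delta^i/p^m$. Since $h^i_m(X_\eps)$ is complete, the symbol map extends uniquely to a continuous
map on $M_m$. Letting $\eps$ vary, we obtain $r_{\eet}$.

{\em Injectivity for $m=1$.} Let $\mu=(\mu_\delta)_\delta\in M_1$ with $\mu_\eps\neq0$, and let $\delta<\eps$. By Proposition
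\ref{frames} and Lemma \ref{kills}, there is a $\delta$-frame $v$ with $f_v(\mu_\delta)\neq0$. By Lemma \ref{transfer} and the
density of the image of $E^i(\sa)$, we have $\Res_v(r_{\eet}(\mu))=f_v(\mu_\delta)$. So $r_{\eet}(\mu)\neq0$.

{\em Surjectivity for $m=1$.} As $M_1$ is compact, it suffices to show that the image is dense. Fix
$\omega\in H^i_{\eet}(X,\Z/p(i))$, $\eps\leq1$ and $r>1$. After an isometry, $z_0=0$ belongs to $\sa$. Put $x_k=z_k/z_0$ and
$g_H=\ell_H/z_0$. On $X_\eps$ we have $\|x\|\leq1/\eps$ and $|g_H|\geq\eps$. Let $A=A_{\eps^2/r^3}$, in the notation of Section
\ref{steinberg}. By Lemma \ref{transfer}, we can choose radii $\eps_H\in(\eps/r^2,\eps/r)$ such that
$$Y:=\{x\in\B^d_{r/\eps}:\ |g_H(x)|\geq\eps_H\text{ for all }H\in A\}$$
is, after rescaling, the domain of a good family. On $\B^d_{r/\eps}$, each $g_{H'}$, $H'\in\sa$, differs by less than
$\eps/r^2$ from a unit multiple of some $g_H$, $H\in A$. Hence $X_\eps\subset Y\subset X$, and we can write
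$$\omega|_Y=\sum_k\iota^*\beta_k\cdot\{\xi_k\},\qquad\xi_k\in E(\sa).$$
The coordinates of $\iota$ are bounded by $1/r$ on $X_\eps$. So $\iota^*\beta_k$ is congruent to the constant
$\beta_k(0)\in\F_p$ modulo $N_r(X_\eps)$. By Lemma \ref{schwarz}, $\omega|_{X_\eps}$ is at distance at most $c_{X_\eps}/r$ from a
sum of symbols. Since $r$ and $\eps$ are arbitrary, the image is dense.

{\em The case $m>1$.} The sequence $0\to M_1\xrightarrow{p^{m-1}}M_m\to M_{m-1}\to0$ is exact by Corollary \ref{free}. The maps
$r_{\eet}$ send it to the exact sequence
$$0\to H^i_{\eet}(X,\Z/p(i))\to H^i_{\eet}(X,\Z/p^m(i))\to H^i_{\eet}(X,\Z/p^{m-1}(i)).$$
The resulting diagram commutes on symbols, hence everywhere by continuity. By induction on $m$ and a diagram chase,
$r_{\eet}$ is bijective. It is a homeomorphism because its source is compact and its target is Hausdorff.
\end{proof}

\begin{thebibliography}{CDHN}
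\bibitem{BMR} T.~Barthel, L.~Mann, R.~Ray, T.~Schlank, A.~Senger, J.~Weinstein, X.~Zhou,
{\em On the chromatic splitting conjecture in coheight $1$}, arXiv:2611.27879.
\bibitem{Ber} V.~Berkovich, {\em \'Etale cohomology for non-Archimedean analytic spaces}.
Inst. Hautes \'Etudes Sci. Publ. Math. 78 (1993), 5--161.
\bibitem{BK} S.~Bloch, K.~Kato, {\em $p$-adic \'etale cohomology}.
Inst. Hautes \'Etudes Sci. Publ. Math. 63 (1986), 107--152.
\bibitem{CSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, C.~Soul\'e,
{\em Torsion dans le groupe de Chow de codimension deux}. Duke Math. J. 50 (1983), 763--801.
\bibitem{CDHN} P.~Colmez, G.~Dospinescu, J.~Hauseux, W.~Nizio\l,
{\em $p$-adic \'etale cohomology of period domains}. Math. Ann. 381 (2021), 105--180.
\bibitem{CDN1} P.~Colmez, G.~Dospinescu, W.~Nizio\l, {\em Cohomology of $p$-adic Stein spaces}.
Invent. Math. 219 (2020), 873--985.
\bibitem{CDN2} P.~Colmez, G.~Dospinescu, W.~Nizio\l,
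{\em Integral $p$-adic \'etale cohomology of Drinfeld symmetric spaces}. Duke Math. J. 170 (2021), 575--613.
\bibitem{Gek} E.-U.~Gekeler, {\em Invertible functions on nonarchimedean symmetric spaces}.
Algebra Number Theory 14 (2020), 2481--2504.
\bibitem{GJ} S.~Gilles, D.~Junger, {\em $\mathbb G_m$-cohomology of $p$-adic Stein spaces}, arXiv:2605.04696.
\bibitem{Hub1} R.~Huber, {\em A generalization of formal schemes and rigid analytic varieties}.
Math. Z. 217 (1994), 513--551.
\bibitem{Hub2} R.~Huber, {\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
Aspects of Mathematics E30, Vieweg, 1996.
\bibitem{Ill} L.~Illusie, {\em Complexe de de Rham--Witt et cohomologie cristalline}.
Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 501--661.
\bibitem{IS} A.~Iovita, M.~Spiess, {\em Logarithmic differential forms on $p$-adic symmetric spaces}.
Duke Math. J. 110 (2001), 253--278.
\bibitem{Jun} D.~Junger, {\em Cohomologie analytique des arrangements d'hyperplans}, arXiv:2012.12729.
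\bibitem{KST} M.~Kerz, S.~Saito, G.~Tamme, {\em $K$-theory of non-archimedean rings. I}.
Doc. Math. 24 (2019), 1365--1411.
\bibitem{Mor} M.~Morrow, {\em $K$-theory and logarithmic Hodge--Witt sheaves of formal schemes in characteristic $p$}.
Ann. Sci. \'Ecole Norm. Sup. 52 (2019), 1537--1601.
\bibitem{OS} P.~Orlik, L.~Solomon, {\em Combinatorics and topology of complements of hyperplanes}.
Invent. Math. 56 (1980), 167--189.
\bibitem{PY} G.~Pignon-Ywanne, {\em Mod $p$ Poincar\'e duality for $p$-adic period domains}, arXiv:2512.25029.
\bibitem{SS} P.~Schneider, U.~Stuhler, {\em The cohomology of $p$-adic symmetric spaces}.
Invent. Math. 105 (1991), 47--122.
\bibitem{dS} E.~de Shalit, {\em Residues on buildings and de Rham cohomology of $p$-adic symmetric domains}.
Duke Math. J. 106 (2001), 123--191.
\bibitem{Shi} A.~Shiho, {\em On logarithmic Hodge--Witt cohomology of regular schemes}.
J. Math. Sci. Univ. Tokyo 14 (2007), 567--635.
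\end{thebibliography}
\end{document}
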